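# The metric of an orbit space determines its smooth structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isometry between orbit spaces of proper isometric actions, or between leaf spaces of closed singular Riemannian foliations, is a diffeomorphism and preserves basic differential forms. This answers three questions of Alexandrino and Lytchak. The result holds for all manifold submetries and in every class $C^k$, with no loss of derivatives. We also prove that a continuous invariant function of a compact group representation is a polynomial of degree at most $d$ if and only if it is one on every line orthogonal to the orbits.

## 1. Introduction

Let $G$ be a closed group of isometries of a Riemannian manifold $M$. The quotient $M/G$ has a metric. It also has a smooth structure, given by the smooth invariant functions. Alexandrino and Lytchak [AL] asked:

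1. Is every isometry $M/G\to N/H$ a diffeomorphism? (Question 1.1.)
2. Does it preserve basic differential forms? (Question 2.2.)
3. Does the same hold for leaf spaces of singular Riemannian foliations with closed leaves? (Question 3.3.)

For representations, the first question asks whether an isometry of orbit spaces identifies the rings of invariant polynomials.

### Previous results

For trivial groups, (1) is the Myers–Steenrod theorem. The restriction theorems of Chevalley and of Luna–Richardson [LR] are special cases of (1). Michor's theorem on polar actions [Mi] is a special case of (2). To my knowledge, the best general results are the following.

* Alexandrino and Lytchak [AL] answered all three questions when the quotient is a Riemannian orbifold. They answered (1) for orbit spaces of dimension at most three.
* Alexandrino and Radeschi [AR] proved that an isometry of leaf spaces is smooth if it preserves the codimensions of the leaves, or if the leaf space has no boundary. For a general isometry, they proved that smooth basic functions pull back to $C^1$ functions.

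Under the hypotheses of [AR], the isometry intertwines the Laplacians of the linear local models. In general it does not, as $\mathbb R^n/O(n)=[0,\infty)$ shows. Moreover, representations of different dimensions can have isometric quotients only if there is boundary [GL, Proposition 1.1].

### New results

Riemannian manifolds are assumed smooth, connected and complete. A *manifold submetry* is a map $\sigma:M\to X$ onto a metric space that sends closed balls onto closed balls of the same radius, and whose fibers, the *leaves*, are smooth embedded submanifolds. A leaf may be disconnected, but its components have equal dimension. All the quotient maps above are examples. A function is *basic* if it is constant on leaves.

Let $X_{\rm reg}$ be the set of points with Euclidean tangent cone. It is open and dense, it is a smooth manifold, and $\sigma$ is a submersion over it (Lemma 4). For $O\subset X$ open, let $\mathcal B^k_\sigma(O)$ consist of the differential forms $\omega$ on $O\cap X_{\rm reg}$ such that $\sigma^*\omega$ extends to a $C^k$ form on $\sigma^{-1}(O)$. The extensions are the *basic forms*. In degree zero they are exactly the basic $C^k$ functions.

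**Theorem A.** *Let $\sigma_i:M_i\to X_i$, $i=1,2$, be manifold submetries, and let $\varphi:O_1\to O_2$ be an isometry between open sets $O_i\subset X_i$. Then $\varphi$ restricts to a diffeomorphism of the regular parts, and*
$$\varphi^*\mathcal B^k_{\sigma_2}(O_2)=\mathcal B^k_{\sigma_1}(O_1)\qquad\text{for every }k\in\{0,1,\dots,\infty\}.$$

Thus all three questions have affirmative answers. For finite $k$, the theorem also extends Sylvester's theorem on $C^k$ functions of the eigenvalues of a symmetric matrix [Sy].

A manifold submetry $\sigma:V\to C$ from a Euclidean vector space is *conical* if $\{0\}$ is a leaf. A line is *horizontal* if it meets a leaf orthogonally.

**Theorem B.** *Let $\sigma:V\to C$ be a conical manifold submetry. A continuous basic function on $V$ is a polynomial of degree at most $d$ if and only if its restriction to every horizontal line is a polynomial of degree at most $d$.*

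Write $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$.

**Corollary C.** *Let $G_i\subset O(V_i)$ be compact. Every isometry $V_1/G_1\to V_2/G_2$ induces an isomorphism $\mathbb R[V_2]^{G_2}\to\mathbb R[V_1]^{G_1}$. The two orbit spaces are isometric if and only if there is a graded isomorphism of these algebras preserving $\Gamma$.*

In particular, the Molien series, the degrees of minimal generators, and coregularity are metric invariants of the orbit space.

### The method

The starting point is the work of Mendes and Radeschi [MR]. They encode a conical manifold submetry by its *Laplacian algebra* of basic polynomials. They pass between algebra and geometry along horizontal lines, whose projections they show to be intrinsic to the quotient.

We use these lines to recover the algebra from the metric. The main observation is that polynomiality along the normal lines of a submanifold is preserved by the Laplacian, and even by every partial derivative. The reason is that all focal times are real. This replaces the division by roots in classical proofs of Chevalley's theorem (compare [Te]).

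The reduction to tangent cones follows [AL, AR]. We carry it out in families, because it is not known whether the leaves of a manifold submetry are spanned by smooth vector fields [LW].

## 2. Known facts

Let $\sigma:M\to X$ be a manifold submetry. Write $L_p$ for the leaf through $p$ and $\nu_p$ for its normal space at $p$. Numbering in [MR] follows the arXiv version.

**(F1)** A geodesic orthogonal to one leaf is orthogonal to every leaf it meets [MR, Appendix B]. The set $X_{\rm reg}$ is open, dense and convex [KL, Theorem 1.2].

**(F2)** For $x\in X$ there are $\varepsilon>0$ and a bijection $\exp_x$ from the $\varepsilon$-ball about the vertex of the tangent cone $T_xX$ onto $B_\varepsilon(x)$. It sends radial segments to minimizing geodesics and depends only on the metric near $x$. Put $L=\sigma^{-1}(x)$.

* The normal exponential map is a diffeomorphism $\nu^{<\varepsilon}L\to\sigma^{-1}(B_\varepsilon(x))$.
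* The nearest-point projection to $L$ is a submersion on each leaf in this tube.
* For $p\in L$, the differential $\sigma_p:\nu_p\to T_xX$ is a conical manifold submetry, and $\sigma(\exp_pv)=\exp_x(\sigma_pv)$ for $|v|<\varepsilon$.

See [KL, Theorem 1.3] and [MR, §3 and Lemma 45].

**(F3)** Let $\sigma_i:M_i\to X$ be two manifold submetries. If $v_i\in\nu_{p_i}$ have the same image in $T_xX$, then $\sigma_1(\exp tv_1)=\sigma_2(\exp tv_2)$ for all $t\in\mathbb R$. Indeed, both curves are *quotient geodesics*, which are defined by the metric of $X$ and determined by their initial data [MR, Lemma 12 and Proposition 14].

**(F4)** Let $\sigma:V\to C$ be conical. Then $C$ is a Euclidean cone with vertex $o=\sigma(0)$, and $\sigma$ commutes with positive dilations. The algebra $A$ of basic polynomials has finitely many homogeneous generators $\rho_1,\dots,\rho_N$, and the leaves are the fibers of $\rho=(\rho_1,\dots,\rho_N)$. The algebra contains $|x|^2$ and is closed under the Laplacian, hence under $\Gamma$ [MR, Proposition 18 and Theorem 19].

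By (F4), multiplication by any nonzero scalar permutes the leaves. We also use standard dimension theory of semialgebraic sets [BCR].

## 3. Polynomiality along normal lines

**Lemma 1.** *Let $U\subset V$ be open, let $L\subset V$ be a submanifold, and let $\Omega\subset\nu L$ be open, with $p+\mathbb Rv\subset U$ for all $(p,v)\in\Omega$. Let $\mathcal P_d$ be the space of $g\in C^\infty(U)$ such that $t\mapsto g(p+tv)$ is a polynomial of degree at most $d$ for all $(p,v)\in\Omega$.*

*(a) The space $\mathcal P_d$ is closed under partial derivatives.*

*(b) Suppose that $U$ is a cone and $L$ lies in a sphere about $0$. If $g\in\mathcal P_d$ is positively homogeneous of integer degree $j\le d$, then all derivatives of $g$ of order $d+1$ vanish at $p$, for every $(p,v)\in\Omega$.*

*Proof.* (a) Fix $(p,v)\in\Omega$ and put $G(t)=\nabla g(p+tv)$. For any curve $(p(s),v(s))$ in $\Omega$ through $(p,v)$, the function
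$$\partial_s|_{s=0}\,g(p(s)+tv(s))=\langle G(t),p'(0)+tv'(0)\rangle$$
is a polynomial in $t$ of degree at most $d$.

For $w$ normal to $L$ at $p$, take $p(s)=p$ and $v(s)=v+sw$. This shows that $t\langle G(t),w\rangle$ is such a polynomial.

The shape operator $S_v$ is symmetric, so $T_pL$ has a basis of eigenvectors with real eigenvalues. If $S_ve=\lambda e$, take $p'(0)=e$ and $v(s)$ parallel in the normal bundle. Then $v'(0)=-\lambda e$, so $(1-\lambda t)\langle G(t),e\rangle$ is such a polynomial.

Since $G$ is continuous on $\mathbb R$, each of these polynomials vanishes at the zero, if any, of the displayed linear factor. Dividing by that factor shows that every component of $G$ is a polynomial of degree at most $d$.

(b) Let $h$ be a derivative of $g$ of order $d+1$. By (a), the polynomial $v\mapsto D^{d+1}h(p)(v,\dots,v)$ vanishes on a nonempty open subset of $\nu_pL$. It therefore vanishes at $v=p\in\nu_pL$. But
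$$h(p+tp)=(1+t)^{j-d-1}h(p),$$
and the exponent is negative. Hence $h(p)=0$. ∎

## 4. Proofs of Theorem B and Corollary C

Let $f$ be continuous, basic, and polynomial of degree at most $d$ on horizontal lines. Radial lines are horizontal, so $f(tx)=\sum_{j\le d}t^jf_j(x)$. Each $f_j$ is a linear combination of positive dilates of $f$, and so satisfies the same hypotheses. We may therefore assume that $f$ is homogeneous.

Let $n=\dim V$, and let $m$ be the maximal rank of $d\rho$. Put
$$V_0=\{\operatorname{rank}d\rho=m\},\qquad U=\{\operatorname{rank}d\rho\ge m-1\}.$$
These are open dense cones. They are unions of leaves, because the Gram matrix $(\Gamma(\rho_i,\rho_j))$ is basic. Leaves in $V_0$ have dimension $n-m$. By (F2), all leaves have dimension at most $n-m$.

**Step 1.** *Let $w=(w_1,\dots,w_m)$ be a smooth submersion on an open set $N\subset V$, constant on the intersection of $N$ with each leaf. Then $f$ is smooth on $N$ and locally constant on the level sets of $w$.*

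On $N\cap V_0$ we have $\ker d\rho=\ker dw$. By density, $d\rho$ vanishes on $\ker dw$ throughout $N$. Thus locally $f=h\circ w$ with $h$ continuous.

For $a\in\mathbb R^m$, the field $v_a=\sum a_i\nabla w_i$ is normal to the leaves. Finite differences of order $d+1$ give
$$f(y)=\sum_{i=1}^{d+1}(-1)^{i+1}\binom{d+1}{i}\,h\big(w(y+iv_a(y))\big)$$
for small $a$. Integrate this against a smooth bump function of $a$ with small support and integral one.

For each $i$, the substitution $b=w(y+iv_a(y))$ is a local diffeomorphism in $a$, depending smoothly on $y$. Hence $f(y)=\int K(y,b)h(b)\,db$ locally, with $K$ smooth and compactly supported in $b$. This proves Step 1. In particular, $f$ is smooth on $V_0$.

**Step 2.** *The function $f$ is smooth on $U$.*

Let $d\rho$ have rank $m-1$ at $x$. Choose $u=(u_1,\dots,u_{m-1})$ among the generators with independent gradients at $x$, and hence along $L_x$.

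Let $\psi_a$ be the time-one flow of $\sum a_i\nabla u_i$. Since $\Gamma(A,A)\subset A$, the map $\rho$ sends trajectories to solutions of one polynomial differential equation in $\mathbb R^N$. As $\rho$ is proper, uniqueness of solutions shows that $\psi_a$ maps leaves onto leaves. The leaf $L_x$ is compact, so for small $\epsilon$ the set
$$\Sigma=\{\psi_a(p):p\in L_x,\ |a|<\epsilon\}$$
is an embedded submanifold and a union of leaves. It has positive codimension, and $u|_\Sigma$ is a submersion near $x$.

Near $x$, let $\pi$ be the nearest-point projection to $\Sigma$, and let $\delta$ be the distance to $\Sigma$. Since leaves are equidistant, $\delta$ is basic. If $y,y'$ lie in one leaf, then
$$d(y',L_{\pi y})=d(y,L_{\pi y})=\delta(y)=\delta(y'),$$
so $\pi y'\in L_{\pi y}$. Thus Step 1 applies off $\Sigma$ with $w=(u\circ\pi,\delta)$.

Lines normal to $\Sigma$ are horizontal. For $y\in\Sigma$ near $x$ and a unit vector $z\perp T_y\Sigma$, write
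$$f(y+tz)=\sum_{i\le d}a_i(y,z)t^i.$$
Interpolation at $d+1$ small positive values of $t$ shows that the $a_i$ are smooth. If $\Sigma$ has codimension one, this proves that $f$ is smooth near $x$.

Otherwise the small normal spheres are connected and lie in level sets of $w$, so $a_i$ is independent of $z$. Replacing $z$ by $-z$ shows that $a_i=0$ for odd $i$. Then $f=\sum_i(a_{2i}\circ\pi)\,\delta^{2i}$ is smooth.

**Step 3.** *Generic horizontal lines lie in $U$.* (Compare [LT].)

The set $\mathcal H=\{(x,v):v\in\nu_x\}$ is semialgebraic. Indeed, $v\in\nu_x$ exactly when, for some $t>0$, the point $x$ is a nearest point to $x+tv$ in $\rho^{-1}(\rho(x))$. The part $\mathcal H_0$ of $\mathcal H$ over $V_0$ is a manifold of dimension $n+m$.

The set $Y=\rho(V\setminus U)$ is empty or has dimension at most $m-2$, by the semialgebraic Sard theorem. Hence $V\setminus U$ has codimension at least two, and $U$ is connected.

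The normal bundle of each leaf has dimension $n$. Therefore
$$B=\{(x+tv,v):(x,v)\in\mathcal H,\ x\notin U,\ t\in\mathbb R\}$$
has dimension at most $(m-2)+n+1<n+m$. So $\mathcal H_0\setminus\overline B$ is open and dense in $\mathcal H_0$. By (F1), each of its elements $(p,v)$ satisfies $p+\mathbb Rv\subset U$.

**Conclusion.** Apply Lemma 1(b) to the leaves $L\subset V_0$, with $\Omega=\nu L\setminus\overline B$. All derivatives of $f$ of order $d+1$ vanish on a dense subset of $U$, hence on $U$. Since $U$ is connected and dense, $f$ is a polynomial of degree at most $d$. The converse is immediate. ∎

*Proof of Corollary C.* Put $A_i=\mathbb R[V_i]^{G_i}$. By (F3) and Theorem B, an isometry $\varphi$ induces an isomorphism $A_2\to A_1$ preserving degrees.

The pullback of $|x|^2$ is a nonnegative quadratic polynomial whose zero set is one orbit. That orbit is a compact affine subspace, hence a fixed point. After a translation, $\varphi$ preserves the vertices, and $\varphi^*$ is graded. It preserves $\Gamma$, because $|\nabla f|$ is the pointwise Lipschitz constant of $f$ on the quotient.

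Conversely, let $F:A_2\to A_1$ be a graded isomorphism preserving $\Gamma$. By the theorem of Procesi and Schwarz [PS], evaluation identifies $V_i/G_i$ with the set of algebra homomorphisms $\chi:A_i\to\mathbb R$ satisfying $\chi(\Gamma(f,f))\ge0$ for all $f$. Thus $F$ induces a bijection of the orbit spaces.

The element $h=F(|x|^2)$ satisfies $\Gamma(h,f)=4f$ for all homogeneous quadratic $f\in A_1$. Taking $f=|x|^2$ gives $h=|x|^2$. Finally, for orbits $x,y$ in a closed ball $D$ about $0$,
$$d(x,y)=\sup\{f(x)-f(y):f\in A_i,\ \Gamma(f,f)\le1\text{ on }D\}.$$
The inequality $\ge$ follows from convexity of $D$. For the other, mollify the distance to the orbit $y$, approximate it in $C^1(D)$ by polynomials, average over $G_i$, and rescale. The formula shows that the bijection is an isometry. ∎

## 5. Families of submetries

A *family* is a map $\sigma:P\times M\to X$, where $P$ is a smooth manifold, such that:

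* each $\sigma^q=\sigma(q,\cdot)$ is a manifold submetry;
* each fiber $\sigma^{-1}(x)$ is an embedded submanifold on which the projection to $P$ is a submersion.

It is *conical* if all $\sigma^q$ are conical with the same vertex. A manifold submetry is a family over a point. Points lying over $X_{\rm reg}$ are called *regular*.

**Lemma 2.** *Let $\sigma:P\times V\to C$ be a conical family, with $C=\mathbb R^l\times C'$ as pointed cones. Locally in $P$, after an orthogonal change of coordinates depending smoothly on $q$, we have*
$$V=\mathbb R^l\oplus Z,\qquad \sigma(q,u,z)=(u,\sigma'(q,z)),$$
*where $\sigma'$ is a conical family onto $C'$.*

*Proof.* The leaves over the points $\pm e_i\in\mathbb R^l$ lie in the unit sphere at distance two from each other. They are therefore single points $\pm\hat e_i(q)$. By the definition of a family, $\hat e_i$ is smooth in $q$.

The identity $|v-\hat e_i|=d(\sigma^qv,e_i)$ shows that $\langle v,\hat e_i\rangle$ is the $i$-th Euclidean coordinate of $\sigma^qv$. In particular the $\hat e_i$ are orthonormal, and we take them as the first coordinate vectors.

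Comparing norms shows that the leaf over $a\in\mathbb R^l$ is $\{(a,0)\}$. Rays from this point project to geodesic rays from $a$, so $\sigma^q$ commutes with the dilations centered at $a$. Compositions of such dilations give all translations along $\mathbb R^l$. This proves the product formula. The fibers of $\sigma'$ are fibers of $\sigma$, so $\sigma'$ is a conical family. ∎

**Lemma 3.** *Let $\sigma:P\times M\to X$ be a family and let $x\in X$. The set $\sigma^{-1}(B_\varepsilon(x))$ is covered by the images of open embeddings $\Psi:P'\times B_\varepsilon(0)\to P\times M$ such that*
$$\sigma\circ\Psi=\exp_x\circ\,\tilde\sigma,$$
*where $\tilde\sigma:P'\times V'\to T_xX$ is a conical family.*

*Proof.* For $(q,p)\in\sigma^{-1}(x)$, the normal spaces at $p$ to the leaves of $\sigma^q$ form a smooth bundle over $\sigma^{-1}(x)$. Trivialize it orthogonally over an open set $P'$, and put
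$$\Psi((q,p),v)=(q,\exp_pv),\qquad \tilde\sigma((q,p),v)=(\sigma^q)_p(v).$$
By (F2), $\Psi$ is an open embedding and the stated identity holds.

The fibers of $\tilde\sigma$ near the zero section correspond under $\Psi$ to open subsets of fibers of $\sigma$. They are therefore submanifolds that submerse to $P$. For fixed $q$, their projections to $P'$ are nearest-point projections between leaves, which are submersions by (F2). Hence these fibers submerse to $P'$. Dilation gives the same for all fibers. ∎

**Lemma 4.**

*(a) The maps $\exp_x$, $x\in X_{\rm reg}$, define a smooth structure on $X_{\rm reg}$, and every family is a submersion over $X_{\rm reg}$.*

*(b) A point is regular if and only if, near it, the fibers are the level sets of a smooth submersion.*

*(c) For every $x\in X$, the map $\exp_x$ is a diffeomorphism between the regular parts of the two $\varepsilon$-balls.*

*(d) For a conical manifold submetry, a horizontal line through a regular point is regular outside a discrete set.*

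*Proof.* (a) If $T_xX$ is Euclidean, Lemmas 2 and 3 show that $\exp_x^{-1}\circ\,\sigma$ is a smooth submersion. Composing it with local smooth sections of $\exp_y^{-1}\circ\,\sigma$ shows that the charts are compatible.

(b) One direction follows from (a). Conversely, if the fibers are level sets of a submersion near $(q,p)$, then $(\sigma^q)_p$ is injective near $0$. By homogeneity it is an injective submetry, hence an isometry.

(c) By (b), the maps $\Psi$ of Lemma 3 match the regular points. Now apply (a) to $\sigma\circ\Psi=\exp_x\circ\,\tilde\sigma$.

(d) Let $\gamma$ be the line. By (c), for $t$ near $t_0$ the point $\gamma(t)$ is regular exactly when $(t-t_0)\gamma'$ is regular for $\sigma_{\gamma(t_0)}$. By (b) and (F4), nonzero scalars preserve regularity. Thus, in a punctured neighborhood of $t_0$, either all times are regular or none is. The set of $t_0$ for which the first alternative holds is open, closed and nonempty. ∎

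## 6. Proof of Theorem A

Throughout this section, $\sigma:P\times V\to C$ is a conical family and $\tau:W\to C$ is a conical manifold submetry with the same vertex. The statements are local in $P$, so we take $P$ to be a coordinate ball. We use the same symbol for a pulled-back form and its continuous extension.

### Polynomial forms

**Lemma 5.** *Suppose $C$ is not a point. Let $\omega$ be an $s$-form on $C_{\rm reg}$ such that the coefficients of $\tau^*\omega$ are homogeneous polynomials of degree $j$. Suppose that $\eta=\sigma^*\omega$ extends smoothly to $P\times(V\setminus0)$. Then the coefficient of $dq_I\wedge dv_J$ in $\eta$ is a homogeneous polynomial in $v$ of degree $j+|I|$, depending smoothly on $q$.*

*Proof.* Dilation by $r$ multiplies $\omega$ by $r^{j+s}$. Hence the coefficient in question is positively homogeneous of degree $j+|I|$. Let $m=\dim C_{\rm reg}$.

Suppose first that $m=1$. The regular leaves then have codimension one, so $C$ is a line or a ray. The line is covered by Lemma 2. On a ray, a nonzero $\omega$ is a multiple of $r^j$ or of $r^jdr$. Restricting $\tau^*\omega$ to a line through $0$ shows that $j+s$ is even. Then $\eta$ is a multiple of the polynomial form $|v|^j$ or $d(|v|^{j+1})$, respectively.

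Now let $m\ge2$. Fix $x\in C_{\rm reg}\setminus\{o\}$, put $\mathcal L=\sigma^{-1}(x)$, and choose $w\in\tau^{-1}(x)$. By Lemmas 2 and 3, each $\xi\in T_xC=\mathbb R^m$ has a unique normal lift $\hat\xi(q,p)$ at $(q,p)\in\mathcal L$. The lift is linear in $\xi$ and smooth in $(q,p)$. Similarly, $\xi$ has a lift $\hat\xi(w)$ for $\tau$. Define maps on $\mathcal L\times\mathbb R^m$ by
$$\Phi(q,p,\xi)=(q,\,p+\hat\xi(q,p)),\qquad \psi(q,p,\xi)=w+\hat\xi(w).$$
By (F3), $\sigma\circ\Phi=\tau\circ\psi$. Hence
$$\Phi^*\eta=\psi^*\tau^*\omega \tag{1}$$
wherever the image is regular. This set is dense by Lemma 4(d). So (1) holds wherever $\Phi$ avoids $P\times\{0\}$. The right side of (1) is polynomial in $\xi$.

Fix $(q,p)\in\mathcal L$ and $v=\hat\xi(q,p)\notin\mathbb Rp$, and let $L$ be the leaf of $\sigma^q$ through $p$. The linear map
$$D(t)=d\Phi_{(q,p,t\xi)}:T_{(q,p)}\mathcal L\oplus\mathbb R^m\longrightarrow T_qP\oplus V$$
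depends affinely on $t$. It is block triangular for the filtrations given by $\mathbb R^m\subset T_pL\oplus\mathbb R^m$ and $\nu_p\subset V$. Its diagonal blocks are a constant isomorphism $\mathbb R^m\to\nu_p$, the map $1-tS_v$, and the identity of $T_qP$. Therefore $\det D(t)$ is a nonzero polynomial with only real roots.

By (1), the coefficients of $\eta(q,p+tv)$ are rational functions of $t$ with only real poles. They are continuous on $\mathbb R$, since the line misses $0$. They are therefore polynomials, of degree at most $j+s$ by homogeneity.

Apply Lemma 1(b) with $U=V\setminus0$ and $\Omega=\{(p,v)\in\nu L:v\notin\mathbb Rp\}$. For fixed $q$, all derivatives of order $j+s+1$ of the coefficients vanish on the regular leaves in $V\setminus0$. These leaves are dense and $V\setminus0$ is connected. So the coefficients are polynomials in $v$. Interpolation at finitely many nonzero points gives smooth dependence on $q$. ∎

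### Extension of jets

We use the following elementary fact twice. If a function is $C^k$ off a proper linear subspace, and it and its derivatives up to order $k$ extend continuously, then the extension is $C^k$.

The next lemma is the classical mollifier form of Whitney extension from a subspace. Fix $k<\infty$ and $\kappa\in C_c^\infty(\mathbb R^l)$ with integral one and vanishing moments of orders $1,\dots,k$. Put
$$\tilde a(u,r)=\int a(u+ry)\kappa(y)\,dy.$$
For $l=0$, put $\tilde a=a$.

**Lemma 6.** *Let $0\le j\le k$, let $a\in C_c^{k-j}(\mathbb R^l)$, and let $Q$ be a homogeneous polynomial of degree $j$ on a Euclidean space $Z\ne0$. Then $E(u,z)=\tilde a(u,|z|)Q(z)$ is $C^k$, and $E(u,z)=a(u)Q(z)+o(|z|^k)$ uniformly in $u$.*

*Proof.* Let $a_0$ be the Taylor polynomial of $a$ of order $k-j$ at $u_0$. The moment conditions give, for $z\ne0$,
$$E(u,z)-a_0(u)Q(z)=Q(z)|z|^{-l}\int(a-a_0)(y)\,\kappa\Big(\frac{y-u}{|z|}\Big)\,dy.$$
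Differentiate $i\le k$ times and set $u=u_0$. The differentiated kernel is $O(|z|^{j-l-i})$, and its support has volume $O(|z|^l)$. On that support, $a-a_0=o(|z|^{k-j})$ uniformly in $u_0$. Hence
$$\partial_u^\alpha\partial_z^\beta E(u,z)=b_\alpha(u)\,\partial^\beta Q(z)+o(|z|^{k-|\alpha|-|\beta|}),$$
where $b_\alpha=\partial^\alpha a$ if $|\alpha|\le k-j$, and $b_\alpha=0$ otherwise. Both claims follow. ∎

### The conical case

**Proposition 7.** *Let $k<\infty$, and let $\omega$ be a form on the regular part of a neighborhood of the vertex of $C$. If $\tau^*\omega$ extends to a $C^k$ form near $0$, then $\sigma^*\omega$ extends to a $C^k$ form near $P\times\{0\}$.*

*Proof.* Write $C=\mathbb R^l\times C'$, allowing $l=0$. We use induction on $\dim W-l$, for all $k$ and all families at once. By Lemma 2 we may assume
$$V=\mathbb R^l\oplus Z,\quad W=\mathbb R^l\oplus Z',\quad \sigma=\mathrm{id}\times\sigma',\quad \tau=\mathrm{id}\times\tau'.$$
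If $\dim W=l$, then $C'$ is a point, $Z=0$, and the claim is clear. Assume $\dim W>l$. Then $Z$ and $Z'$ are nonzero.

**Step 1: transfer away from $\mathbb R^l$.** Put $C^*=\mathbb R^l\times(C'\setminus\{o\})$, and let $\zeta\in\mathcal B_\tau^k(C^*)$. We claim that $\sigma^*\zeta$ is $C^k$ on $\{z\ne0\}$.

For $y=\tau(w)\in C^*$, the cone $T_yC$ splits off $\mathbb R^{l+1}$, the extra factor being the radial direction. Since $\dim\nu_w-(l+1)<\dim W-l$, the induction hypothesis applies to $\tau_w:\nu_w\to T_yC$.

The form $\exp_y^*\zeta$ is defined by Lemma 4(c). Its pullback by $\tau_w$ is the pullback of $\tau^*\zeta$ by $v\mapsto w+v$, and so is $C^k$. By induction and Lemma 3, $\sigma^*\zeta$ is $C^k$ near $\sigma^{-1}(y)$. This proves the claim.

We obtain a linear map $T:\tau^*\zeta\mapsto\sigma^*\zeta$. It sends basic $C^k$ forms on $W\setminus\mathbb R^l$ to $C^k$ forms on $P\times(V\setminus\mathbb R^l)$. Give both spaces the topology of $C^k$ convergence on compact sets.

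Over the regular set, both the condition of being a pullback and the map $T$ are compatible with pointwise limits. So the domain is a Fréchet space and $T$ has closed graph. Therefore $T$ is continuous.

**Step 2: the Taylor part.** Multiplying by a radial cutoff, assume that $\alpha=\tau^*\omega$ is $C^k$ on $W$ with compact support. Write $\alpha=\sum_Kdu_K\wedge\alpha^K$, where the $\alpha^K$ contain no $du_i$. By the product structure, each $\alpha^K$ is basic. We may therefore assume that $\alpha$ is an $s$-form containing no $du_i$.

For each $u$, the form $\alpha(u,\cdot)$ is $\tau'$-basic. So are its homogeneous Taylor terms $\alpha_j(u,\cdot)$ at $0$, by induction on $j$ and the formula
$$\alpha_j=\lim_{r\to0^+}r^{-j-s}\,h_r^*\Big(\alpha-\sum_{i<j}\alpha_i\Big),\qquad h_r(z)=rz.$$
For each $j\le k$, choose a basis $(\theta_{ji})_i$ of the $\tau'$-basic $s$-forms whose coefficients are homogeneous polynomials of degree $j$. Then, uniformly in $u$,
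$$\alpha=\sum_{j,i}a_{ji}(u)\theta_{ji}+o(|z|^k),\qquad a_{ji}\in C_c^{k-j}(\mathbb R^l).$$
Put
$$\beta=\sum_{j,i}\tilde a_{ji}(u,|z|)\,\theta_{ji}.$$
This form is basic, because $u$ and $|z|$ are basic. By Lemma 6, it is $C^k$ and $\alpha-\beta=o(|z|^k)$.

By Step 1, applied for every $k$, the form $T\theta_{ji}$ is smooth on $\{z\ne0\}$. Lemma 5, applied to $\sigma'$ and $\tau'$, shows that its coefficients are polynomials in $z$, smooth in $q$, with all terms of degree at least $j$. Each term is thus a smooth function times a monomial in $z$ of degree $j$. By Lemma 6,
$$T\beta=\sum_{j,i}\tilde a_{ji}(u,|z|)\,T\theta_{ji}$$
extends to a $C^k$ form on $P\times V$.

**Step 3: the flat remainder.** The basic form $R=\alpha-\beta$ is $C^k$ and is $o(|z|^k)$ uniformly in $u$. So its derivatives up to order $k$ vanish on $\mathbb R^l$.

Let $(q_n,u_n,z_n)\to(q,u,0)$ in $P\times V$, with $r_n=|z_n|>0$. On both $V$ and $W$, put $H_n(v)=(u_n,0)+r_nv$. These maps cover the same map of $C$, so $T$ commutes with $H_n^*$.

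By Taylor's theorem, $r_n^{-k-s}H_n^*R\to0$ in $C^k$ on compact sets. By continuity of $T$,
$$r_n^{-k-s}H_n^*TR\to0$$
in $C^k$ on compact subsets of $P\times(V\setminus\mathbb R^l)$.

Let $c$ be the coefficient of $dq_I\wedge dv_J$ in $TR$. Pullback by $H_n$ contributes the factor $r_n^{|J|}$, and $|J|\le s$. Evaluating derivatives at $(q_n,0,z_n/r_n)$ therefore gives
$$\partial_q^\mu\partial_v^\lambda c(q_n,u_n,z_n)=o\big(r_n^{\,k-|\lambda|}\big),\qquad |\mu|+|\lambda|\le k.$$
All these derivatives extend continuously by zero to $\{z=0\}$. Hence $TR$ extends to a $C^k$ form, and so does $\sigma^*\omega=T\beta+TR$. ∎

### The general case

*Proof of Theorem A.* Let $x\in O_1$ and $y=\varphi(x)$. The isometry induces an isometry $T_xX_1\to T_yX_2$ that commutes with the exponential maps. Use it to identify both cones with a cone $C$. By Lemma 4(a), $\varphi$ is a diffeomorphism of the regular parts.

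Let $k<\infty$ and $\omega\in\mathcal B^k_{\sigma_2}(O_2)$. By Lemma 4(c), the form
$$\omega_0=\exp_y^*\omega=\exp_x^*\varphi^*\omega$$
is defined on the regular part of a neighborhood of the vertex of $C$.

Choose $p\in\sigma_2^{-1}(y)$ and put $\tau=(\sigma_2)_p$. By (F2), $\tau^*\omega_0$ is the pullback of $\sigma_2^*\omega$ by $\exp_p|_{\nu_p}$, so it is $C^k$ near $0$.

Apply Proposition 7 to the conical families that Lemma 3 associates with $\sigma_1$ at $x$. It shows that $\sigma_1^*\varphi^*\omega$ extends to a $C^k$ form near $\sigma_1^{-1}(x)$. These local extensions agree, since regular points are dense. Thus $\varphi^*\omega\in\mathcal B^k_{\sigma_1}(O_1)$.

The same argument for $\varphi^{-1}$ gives equality. The case $k=\infty$ follows by intersecting over all finite $k$. ∎
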